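\documentclass[12pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\HH{\mathbb H}
\def\s{\mathfrak s}

\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\newtheorem{defn}[dfn]{Definition}
\newtheorem{rem}[dfn]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{cor}[dfn]{Corollary}
\newtheorem{conj}[dfn]{Conjecture}

\title[Flat conformal structures on circle bundles and connected sums]
{Flat conformal structures on circle bundles and on connected sums of 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

1.1. Here is a naive question. Every closed oriented 3-manifold is a branched
covering of $S^3$. Away from a link it therefore carries a {\em flat conformal
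structure}, that is, an atlas with values in $S^3$ and M\"obius transition maps
(equivalently, a conformal class of locally conformally flat metrics). How much
does one have to change the manifold in order to get rid of the link?

Some change is unavoidable: Goldman \cite{G1} showed that closed Nil- and
Sol-manifolds have no flat conformal structure. We shall prove that one
operation always suffices, and that it may be performed anywhere. Take an
arbitrary framed knot and replace its neighborhood by the product of a circle
and a surface of large genus.

\medskip
1.2. Let $\Sigma_{g,b}$ be the compact oriented surface of genus $g$ with $b$
boundary circles. Let $E$ be a compact connected oriented 3-manifold bounded by
a torus, and let $\mu,\lambda\subset\partial E$ be simple closed curves crossing
once. Put
$$
E(g)=E\cup(\Sigma_{g,1}\times S^1),
$$
where the fiber $S^1$ is glued to $\mu$ and $\partial\Sigma_{g,1}\times\{1\}$ is
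glued to $\lambda$.

\begin{defn}
Let $F\subset \operatorname{int}E$ be a compact connected oriented surface with
nonempty boundary, and let $\psi$ be a homeomorphism of $F$ which is the identity
near $\partial F$. For $k\in\Z$ the {\em twisted manifold} $E_k$ is obtained by
cutting $E$ along $F$ and gluing the two sides back by $\psi^k$. It has the same
boundary as $E$, with the same curves $\mu,\lambda$.
\end{defn}

\begin{thm}\label{main}
Given $E,\mu,\lambda,F,\psi$, there is a number $g_0$ such that $E_k(g)$ admits a
flat conformal structure for every $g\ge g_0$ and every $k\in\Z$.
\end{thm}

Neither irreducibility of $E$ nor incompressibility of $\partial E$ or $F$ is
assumed, and $g_0$ does not depend on $k$.

\medskip
1.3. The first special case concerns circle bundles. Write $\mathcal S(e,g)$ for
the oriented circle bundle of Euler number $e$ over the closed oriented surface of
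genus $g$. Let $E=D^2\times S^1$, let $\mu$ be the fiber and $\lambda=\partial D^2$,
and let $\psi$ be the Dehn twist of a vertical annulus $F$. Then
$E_k(g)=\mathcal S(\pm k,g)$, and we obtain:

\begin{thm}\label{bundles}
There is a number $g_0$ such that $\mathcal S(e,g)$ admits a flat conformal
structure for every $g\ge g_0$ and {\em every} $e\in\Z$.
\end{thm}

For general $E$, let $F$ be an annular neighborhood of $\mu$ in $\partial E$,
pushed inside. Twisting along $F$ amounts to replacing $\lambda$ by
$\lambda\pm k\mu$. Hence:

\begin{cor}\label{gluing}
Fix $E$ and $\mu$. If $g$ is large enough, then all the manifolds obtained by gluing
$\Sigma_{g,1}\times S^1$ to $E$ so that the fiber goes to $\mu$ admit flat conformal
structures.
\end{cor}

In particular, Theorem \ref{bundles} extends to oriented Seifert manifolds with
orientable base and a fixed list of exceptional fibers.

\medskip
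1.4. The first flat conformal structures on $\mathcal S(e,g)$ with $e\ne0$, $g\ge2$ were found
by Gromov, Lawson and Thurston \cite{GLT}, Kuiper \cite{Ku} and Kapovich
\cite{Ka1}. They are ideal boundaries of hyperbolic disc bundles. Anan'in and
Chiovetto \cite{AC} reached $|e|=\frac35(2g-2)$ with examples of this kind. The
inequality $|e|\le 2g-2$ was conjectured in \cite{GLT}; see Ho \cite{Ho} for its
form concerning flat conformal structures. In the direction of this conjecture
Kapovich proved the following, as a consequence of his estimate for the
intersection pairing on hyperbolic 4-manifolds.

\begin{thm}[Kapovich \cite{Ka4}]\label{kap}
If $\mathcal S(e,g)$ carries a flat conformal structure whose developing map is not
onto, then $|e|$ is bounded by a function of $g$.
\end{thm}

By Theorem \ref{bundles} the hypothesis on the developing map cannot be removed.
Without it, no function of $g$ bounds the Euler number.

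\medskip
1.5. For the second special case let $Y$ be a closed oriented 3-manifold,
$E=Y\#(D^2\times S^1)$, and this time let $\mu=\partial D^2$. The solid torus and
$\Sigma_{g,1}\times S^1$ together form $\partial(\Sigma_{g,1}\times D^2)$, so that
$E(g)=Y\#2g(S^1\times S^2)$. Since connected sums of conformally flat manifolds are
conformally flat \cite{Kul}, we get:

\begin{thm}\label{stable}
For every closed connected oriented 3-manifold $Y$, the manifold
$Y\#n(S^1\times S^2)$ admits a flat conformal structure for all sufficiently large $n$.
\end{thm}

The model for such statements is the theorem of Taubes \cite{T}, by which a closed
oriented 4-manifold acquires an anti-self-dual metric after sufficiently many
blow-ups. For flat conformal structures, Hwang \cite{Hw} showed that $Y$ is a
summand of {\em some} conformally flat manifold, and Kapovich \cite{Ka3} showed the
same for spin 4-manifolds. In those results the second summand is tailored to the
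first. Luo \cite{Luo} constructed flat conformal structures with cone singularities
on all closed orientable 3-manifolds.

The uniformity in $k$ in Theorem \ref{main} has the following consequence.

\begin{thm}\label{virtual}
Every closed oriented 3-manifold which is not prime has a finite covering that
admits a flat conformal structure.
\end{thm}

This includes connected sums of Nil- and Sol-manifolds, although no finite covering
of their summands is conformally flat. For a large class of Haken manifolds the
existence of conformally flat finite coverings is due to Kapovich \cite{Ka2}.

\medskip
1.6. The proof of Theorem \ref{main} has three parts.

First we put a flat conformal structure on $\Sigma_{g,1}\times S^1$ whose boundary
looks like the inside of a tube around a given knot in $S^3$. This is a variant
of the necklaces of \cite{GLT,Ku}. A fiberwise covering of this piece can replace
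the neighborhood of a branch curve.

Next we show that the branch curve may be prescribed.

\begin{thm}\label{knots}
Let $L$ be a knot in a closed connected oriented 3-manifold $X$. There is a branched
covering $X\to S^3$ which fails to be a local homeomorphism exactly along $L$. It is
injective on $L$ and has local degree $2$ or $3$ there.
\end{thm}

We start with a wrinkled map of Eliashberg and Mishachev \cite{EM} and turn each
wrinkle inside out, which produces an unknotted branch circle. These circles are
then joined to $L$ by a version of the move of Montesinos \cite{Mo}.

Finally, to make $g_0$ independent of $k$, we cut a single structure along a closed
surface and insert arbitrarily many copies of one block. This is an analogue of the
grafting of projective structures (see \cite{G3}), except that here each inserted
block changes the topology.

\medskip
1.7. We do not estimate $g_0$. Also, our structures are not claimed to be ideal
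boundaries of hyperbolic 4-manifolds; for large $|e|$ they cannot be, by Theorem
\ref{kap}. So nothing here decides the conjecture of \cite{GLT} for hyperbolic plane
bundles. Theorem \ref{bundles} is false in genus one, by \cite{G1}. We expect that
this is the only exception.

\begin{conj}
In Theorem \ref{bundles} one can take $g_0=2$.
\end{conj}

1.8. Section 2 deals with necklaces. Theorem \ref{main} is then proved in two cases:
the untwisted case $k=0$, together with Theorem \ref{knots} (Section 3), and the
general case (Section 4). Theorem \ref{virtual} is deduced in the Appendix.

\section{Geometry of necklaces}

2.1. {\bf Notation.} All 3-manifolds are oriented. An {\em immersion} is an
orientation-preserving locally injective map of a 3-manifold to $S^3$. It pulls back
the flat conformal structure and the spin structure of $S^3$. Since homeomorphisms of
3-manifolds are isotopic to diffeomorphisms, we pass freely between the smooth and
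topological categories; in particular, an immersion with smooth boundary image can be made
smooth by an isotopy of the source.

Let $G=SO_0(4,1)$ be the group of orientation-preserving M\"obius transformations of
$S^3=(\C\times\R)\cup\{\infty\}$, with coordinates $(w,s)$. For $\tau\in\C$ with
$\operatorname{Re}\tau>0$ put
$$
H_\tau(w,s)=(e^\tau w,|e^\tau|s),\qquad T_\tau=\{w\ne0,\ s=0\}/\langle H_\tau\rangle .
$$
The fundamental group of the torus $T_\tau$ is generated by the {\em circle} $|w|=1$
and the {\em spiral} $\sigma_\tau(t)=(e^{t\tau},0)$, $0\le t\le1$. The torus depends
only on $e^\tau$, whereas the spiral remembers $\tau$. The quotients by $H_\tau$ of the sets
$\{0\le s<\delta|w|\}$ and $\{-\delta|w|<s\le0\}$, for small $\delta>0$, are the {\em upper}
and {\em lower collars} of $T_\tau$.

\medskip
2.2. We first fill in the lower side of $T_\tau$.

\begin{lem}\label{cap}
There is $\varepsilon>0$ with the following property. Let $d\ge1$ be odd,
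$|\Theta|<\varepsilon d$ and $\tau=d+i\Theta$. Then $\Sigma_{(d+1)/2,1}\times S^1$ has a
flat conformal structure in which a neighborhood of the boundary is a lower collar of
$T_\tau$, the fiber is homotopic to the circle, and the boundary of the base is
homotopic to $\sigma_\tau$.
\end{lem}

\proof Suppose first that $d=1$. The set $\{w\ne0\}$ is conformally $\HH^2\times S^1$,
where $\HH^2$ is the half-plane with coordinates $(s,|w|)$. Accordingly
$PSL_2(\R)\times SO(2)\subset G$. Let $J$ generate the Lie algebra of $SO(2)$. Take a
hyperbolic one-holed torus with geodesic boundary of length $1$, developed into
$\{s\le0\}$ so that $\{s=0\}$ covers the boundary. Its holonomy is generated by
hyperbolic elements $a,b\in PSL_2(\R)$ with $[a,b]=aba^{-1}b^{-1}=H_1$. The product
of this surface with $S^1$ is the required structure for $\Theta=0$.

We claim that arbitrarily small neighborhoods of $(a,b)$ in $G\times G$ contain pairs with commutator
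$H_{1+i\Theta}$, for all sufficiently small $\Theta$. The centralizer of $a$ contains a copy of
$SO(3)$ whose Lie algebra contains $J$. Choose $z$ in this $SO(3)$, close to the identity,
with $\operatorname{Ad}(z)J\ne J$. Then $[a,bz]=H_1$. The group $\langle a,bz\rangle$ contains
$a$ and $bab^{-1}$, which generate a Zariski dense subgroup of $PSL_2(\R)$; the vectors of
$\mathfrak{so}(4,1)$ fixed by this subgroup are the multiples of $J$. As $bz$ moves $J$, no nonzero
vector is fixed by both $a$ and $bz$. This is exactly the condition for the commutator map
$G\times G\to G$ to be a submersion at $(a,bz)$ \cite{G2}, and the claim follows.

Enlarge our product manifold by an exterior collar. By the Ehresmann--Thurston principle
\cite[Theorem I.1.7.1]{CEG}, a representation close to its holonomy is the holonomy
of a flat conformal structure whose developing map is $C^1$-close to the original one on
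compact sets. If the new boundary holonomy is $H_{1+i\Theta}$, then in the collar the preimage of the plane
$\{s=0\}$ is a torus close to the old boundary, and it develops diffeomorphically onto
$T_{1+i\Theta}$. Cut along this torus. By closeness, the fiber and the boundary of the base
are homotopic to the circle and to $\sigma_{1+i\Theta}$. This settles the case $d=1$ and defines $\varepsilon$.

For odd $d$, let the two generators of $\pi_1\Sigma_{1,1}$ act on $\Z/d$ by $x\mapsto x+1$ and
$x\mapsto-x$. Their commutator is the $d$-cycle $x\mapsto x+2$. The associated covering
therefore has connected boundary and genus $(d+1)/2$. Lift to it the structure with
parameter $1+i\Theta/d$. \qed

\medskip
2.3. Now we make the boundary follow an arbitrary knot.

\begin{prop}\label{necklace}
Let $V$ be a closed tubular neighborhood of a smooth knot $K\subset S^3$, and let
$\ell\subset\partial V$ be any longitude. For all sufficiently large $g$ there is a flat conformal
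structure on $\Sigma_{g,1}\times S^1$ in which a neighborhood of the boundary is isomorphic
to a neighborhood of $\partial V$ in $V$, the fiber corresponding to the meridian and the
boundary of the base to $\ell$.
\end{prop}

\proof Step 1. Assume $V\subset\R^3$. For a large $m=4h$, inscribe in $K$ an equilateral polygon
with $m$ sides. (Step along $K$ by equal chords and adjust their length by continuity.) The
balls $B_i$, $i\in\Z/m$, centered at the vertices and of radius half the side, lie in
$\operatorname{int}V$. The balls $B_i$ and $B_{i+1}$ are tangent at a point $p_i$, and there are no other
intersections. Let $O$ be $V$ with the open balls and the points $p_i$ removed. It is the
product of a meridional circle with an annulus, from one boundary circle of which $m$
points have been deleted.

For $i\equiv1,2\pmod4$ choose $\gamma_i\in G$ which takes the exterior of $B_i$ to the interior of
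$B_{i+2}$, with
$$
\gamma_i(p_{i-1})=p_{i+2},\qquad \gamma_i(p_i)=p_{i+1}.
$$
Glue the spherical faces of $O$ in pairs by these maps. The faces are disjoint, so the quotient
$Z$ has a flat conformal structure. Each gluing reverses both the boundary orientation and
the direction of $K$, so it preserves the oriented meridians. On the annulus we have performed the
standard identification of the sides of a $4h$-gon, which has one cycle of vertices. Hence
$$
Z\cong(\Sigma_{h,1}\setminus\{\mathrm{point}\})\times S^1,\qquad\partial Z=\partial V .
$$

\medskip
Step 2. Consider the end of $Z$. If $p_i$ is moved to $\infty$, the part of $O$ near $p_i$ becomes a
horizontal slab with a bounded set removed. Going once around the cycle of vertices, we develop $m$ such
slabs one on top of another. The holonomy $H$ of this loop is a similarity which preserves
the upward direction and takes the bottom plane of the stack to the top plane. Its linear part is
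$(w,s)\mapsto(\zeta w,|\zeta|s)$ for some $\zeta\in\C^*$.

Replace $\gamma_1$ by $\gamma_1\delta_u$, where $\delta_u\in G$ fixes $p_0$ and $p_1$ and has the scalar
derivatives $u$ and $u^{-1}$ there, $u>0$. This is allowed, since $\delta_u$ preserves $B_1$. The
loop around the vertex crosses the corresponding edge of the polygon once near each of its ends,
in opposite directions. Therefore $\zeta$ is multiplied by $u^2$ or by $u^{-2}$. Thus $|\zeta|$ can
be given any value, while $\zeta/|\zeta|$ stays fixed.

Let $|\zeta|>1$ and put the finite fixed point of $H$ at the origin. Since $H$ moves the bottom plane
upward, the stack is $\{s_0\le s\le|\zeta|s_0\}$ with $s_0>0$. Consequently
$\{0<s<\delta|w|\}/\langle H\rangle$ is a neighborhood of the end of $Z$ for small $\delta$. Add the torus
$\{w\neq 0, s=0\}/\langle H\rangle$ to $Z$. We obtain a flat conformal structure on
$\overline Z\cong\Sigma_{h,2}\times S^1$, in which the new boundary component has an upper collar and
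the fiber is homotopic to the circle.

\medskip
Step 3. Choose a section of $\overline Z$ which meets $\partial V$ in $\ell$. Its other boundary
curve is homotopic to $\sigma_\tau$ for a unique logarithm $\tau=\log|\zeta|+i\Theta$ of $\zeta$. As $u$
varies in the range where $|\zeta|>1$, the number $\Theta$ varies continuously and $e^{i\Theta}$ is
constant. So $\Theta$ is constant.

Let $d$ be any odd number with $\varepsilon d>|\Theta|$, and choose $u$ so that $\log|\zeta|=d$. Glue the
manifold of Lemma \ref{cap} to $\overline Z$ along $T_\tau$. The two collars fit together, and so do the
fibers and the sections. The result is the required structure, with $g=h+(d+1)/2$. Every
sufficiently large integer is of this form. \qed

\medskip
2.4. We shall use Proposition \ref{necklace} in the following way.

\begin{defn}
Let $T$ be a boundary torus of a 3-manifold $M$, and $\mu\subset T$ an essential simple closed curve.
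An immersion $f:M\to S^3$ is {\em tubular at} $(T,\mu)$ if there is a tubular neighborhood $V$ of a smooth
knot such that $f$ maps a collar of $T$ by a finite covering onto a collar of $\partial V$ in
$S^3\setminus\operatorname{int}V$, the curve $\mu$ covers a meridian of $V$, and $\pi_1T\to\pi_1V$ is onto.
\end{defn}

\begin{cor}\label{fill}
Let $f$ be tubular at $(T,\mu)$ and let $\lambda\subset T$ cross $\mu$ once. For all sufficiently large $g$,
the flat conformal structure induced by $f$ extends over a copy of $\Sigma_{g,1}\times S^1$ attached to $T$,
with the fiber glued to $\mu$ and the boundary of the base glued to $\lambda$.
\end{cor}

\proof The curve $f(\lambda)$ is homotopic to a longitude $\ell$. The subgroup $f_*\pi_1T\subset\pi_1\partial V$
is generated by $\ell$ and the $r$-th power of the meridian, for some $r\geq 1$. So the covering $T\to\partial V$
extends to the $r$-fold fiberwise covering of the manifold given by Proposition \ref{necklace} for $\ell$.
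Attach this covering to $M$. A two-sided collar of $T$ then covers a two-sided collar of $\partial V$ in
$S^3$. \qed

\section{Proof of Theorem \ref{main} in the untwisted case}

3.1. We prove a relative statement, which will be needed again in Section 4.

\begin{prop}\label{imm}
Let $M$ be a compact 3-manifold, $T$ a boundary torus and $\mu\subset T$ an essential simple closed curve.
Let $A\subset M\setminus T$ be a compact polyhedron, possibly empty, which contains $\partial M\setminus T$ and
has connected complement. Let $f_0$ be a smooth immersion of a neighborhood of $A$, and let $\s$ be a spin
structure on $M$ which agrees near $A$ with the one induced by $f_0$.

Then there is an immersion $f:M\to S^3$ which equals $f_0$ near $A$, induces $\s$, and is tubular at $(T,\mu)$.
\end{prop}

Every oriented 3-manifold has a spin structure. So Proposition \ref{imm} with $M=E$, $A=\emptyset$, together with
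Corollary \ref{fill}, proves Theorem \ref{main} for $k=0$.

We say that a map to $S^3$ is {\em $r$-fold along a link} $\Lambda$ if it is an immersion off $\Lambda$ and,
near each point of $\Lambda$, has the form $(z,t)\mapsto(z^r,t)$, $z\in\C$, $t\in\R$, in topological
coordinates on the source and smooth coordinates on the target.

Recall that the {\em standard wrinkle} is the germ, along the unit ball $D^3\subset\R^2\times\R$, of the map
$$
W(y,x)=\bigl(y,\ x^3+3(|y|^2-1)x\bigr).
$$
It has folds along the open hemispheres $\partial D^3\cap\{\pm x>0\}$ and cusps along the equator. It maps $D^3$
homeomorphically, reversing the orientation, onto the {\em lens}
$\{(y,v):|y|\le1,\ |v|\le2(1-|y|^2)^{3/2}\}$. We call the image of the equator the {\em rim} of the lens.
Fix a framing of $S^3$, so that a smooth immersion induces a framing of its source. We need the following case
of the wrinkling theorem.

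\begin{thm}[Eliashberg--Mishachev {\cite[Theorem 1.5A]{EM}}]\label{wrinkle}
Let $M$ be a compact framed 3-manifold and $C\supset\partial M$ a closed subset. Let $f_1:M\to S^3$ be a map which
near $C$ is a smooth immersion inducing the given framing. Then there are a smooth map $f_2:M\to S^3$, equal to
$f_1$ near $C$, and finitely many disjoint balls $Q_i\subset M\setminus C$ with the following properties. Near
$Q_i$ the map $f_2$ is the standard wrinkle, in suitable smooth coordinates on the source and the target. Outside
the balls it is an immersion, and the framing it induces there is homotopic to the given one.
\end{thm}

3.2. We also need a local move. For $r=2$ it is the move of Montesinos \cite{Mo}, seen from the source rather
than from the target.

\begin{lem}\label{move}
Let $\pi:\widetilde\Delta\to\Delta$ be a connected branched covering of a disc, of degree $2r-1$. Suppose it has exactly two
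critical points, both of local degree $r\ge2$, with distinct images. Then the map
$\pi\times\mathrm{id}:\widetilde\Delta\times[0,1]\to\Delta\times[0,1]$ can be changed, away from the boundary, into a map which is
$r$-fold along a two-strand braid with a single crossing.
\end{lem}

\proof Put $p_b(z)=\int_0^z(\xi^2-b)^{r-1}d\xi$. The monodromy of $\pi$ consists of two $r$-cycles which act
transitively on $2r-1$ letters, and so have exactly one letter in common. Such a pair is unique up to
conjugation. The polynomial $p_1$ has the critical points $\pm1$ with distinct values $\pm p_1(1)$. Hence we may
assume that $\pi$ is the restriction of $p_1$ over a round disc $\Delta$, as large as we please.

Let $b(t)$ run once around the unit circle, with $b(t)=1$ for $t$ near $0$ and $1$. Let $\chi$ be a smooth function
equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Set
$$
P_t(z)=p_1(z)+\chi(|z|/R)\,\bigl(p_{b(t)}(z)-p_1(z)\bigr).
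$$
For $R\le|z|\le2R$ the derivative of the second term is $O(R^{2r-4})$, while $|p_1'|$ is of order $R^{2r-2}$. So for
large $R$ the map $P_t$ is an orientation-preserving local diffeomorphism except at $z=\pm\sqrt{b(t)}$, where it is
holomorphic of local degree $r$. These two points make half a turn about each other. Take $\Delta$ so large that it contains all the sets
$P_t(\{|z|\le2R\})$ in its interior. Then $(z,t)\mapsto(P_t(z),t)$ is the required map. \qed

\medskip
3.3. Step 1. We begin the proof of Proposition \ref{imm}. Let $X=M\cup(D^2\times S^1)$ be the Dehn filling along
$\mu$, and $L$ the core of the added solid torus. Near this solid torus define
$$
f(z,t)=(z^re^{ijt},t)\in\C\times(\R/2\pi\Z)\subset S^3,\qquad r\in\{2,3\},\quad j\in\{0,1\}.
$$
In these coordinates, the differential of $f$ along the meridian and along the longitude of $T$ is homotopic to a loop in $SO(2)$ of degree
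$r-1$ and $j$ respectively. So the four choices of $(r,j)$ induce the four spin structures near $T$. Choose the one which
gives $\s$. From now on $r$ is fixed.

We now have an immersion near $C=A\cup T$. A map to $S^3$ from a subpolyhedron of a 3-dimensional polyhedron always
extends, so this immersion extends to a map $M\to S^3$. Its framing differs from a framing of $M$ representing $\s$ by a map
from a neighborhood of $C$ to $GL_3^+(\R)\simeq SO(3)$. This map lifts to the double covering $S^3$, because the spin
structures agree, and therefore it extends over $M$ as well. Thus Theorem \ref{wrinkle} applies. We get a map
$f:X\to S^3$ which equals $f_0$ near $A$, is $r$-fold near $L$, has wrinkles along disjoint balls $Q_i$, and elsewhere is an
immersion inducing $\s$.

\medskip
3.4. Step 2. {\em Turning the wrinkles inside out.} The lens $f(Q_i)$ is a tame ball, so the closure of
$S^3\setminus f(Q_i)$ is a ball too. Replace $f|Q_i$ by a homeomorphism onto this complementary ball, with the same
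boundary values.

At a point of an open hemisphere of $\partial Q_i$, the outer side of $\partial Q_i$ is mapped into the lens, and the inner side
is now mapped out of it. Hence the new map is an orientation-preserving local homeomorphism there, as well as inside $Q_i$.

Consider a point of the equator, a small ball $B$ around its image, and the component of $f^{-1}(B)$ which contains the point.
Before the change, a point of $B$ outside the lens had one preimage in this component, and a point inside the lens had three. The
first has gained a preimage and the second has lost one. So over the complement of the rim we have a double covering. It is
connected, since an arc does not separate a 3-manifold. Thus the new map is $2$-fold along the equator.

Let $D_i$ be the closed upper hemisphere of $\partial Q_i$. It is a disc bounded by the equator, and $f$ embeds it as a tame disc.

\medskip
3.5. Step 3. {\em Adding sheets.} Suppose that $f$ embeds a tame disc $D\subset X$ as a tame disc with smooth boundary. Suppose also that
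$D$ is either disjoint from the branch link or meets it exactly in $\partial D$. Cut $X$ along $D$, cut a copy of $S^3$ along
$f(D)$, and glue the two crosswise. The sphere cut along a tame disc is a ball. So the new manifold is again $X$, and we may
regard the operation as a change of $f$ in a small neighborhood of $D$. The local degree along $\partial D$ increases by one,
and no other branching appears. We call this {\em adding a sheet along $D$}.

If $r=3$, add a sheet along each $D_i$. Now $f$ is $r$-fold along the link $L\cup\bigcup_i\partial D_i$.

\medskip
3.6. Step 4. {\em Joining the branch circles to $L$.} Since $M\setminus A$ is connected, there are disjoint arcs
$\alpha_i\subset X\setminus A$ from $L$ to $\partial D_i$ whose interiors miss $L$ and all the balls $Q_j$. We take $\alpha_i$ to
meet the added solid torus in one radius, and to arrive at $Q_i$ along a ray $\{x=0,\ y=\rho y_0,\ \rho\ge1\}$ of the standard
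wrinkle. By general position we may assume that $f(\alpha_i)$ is a smoothly embedded arc. A regular neighborhood $U$ of the
union of the added solid torus, the arcs $\alpha_i$ and the balls $Q_i$ is a solid torus with core $L$, disjoint from $A$. All
changes of $f$ after Step 1 take place inside $U$.

Thicken $\alpha_i$ to a narrow strip $R_i$, embedded by $f$, whose two short sides lie on $L$ and on $\partial D_i$. Near the image of the
midpoint of each short side choose a small coordinate cylinder $\Delta\times I\subset S^3$, with $\Delta\subset\C$ the unit disc, as
follows. The map $f$ is $(z,t)\mapsto(z^r,t)$ on the component of the preimage of the cylinder which contains that midpoint, and
$f(R_i)$ meets the cylinder exactly in $[0,1]\times I$. Shorten the strip at both ends and round its corners, to get a disc
$R_i'\subset R_i$, disjoint from the branch link, whose image meets each of the two cylinders in $[\frac12,1]\times I$. The two pieces of
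$R_i$ over $[0,\frac12]\times I$ will be called the {\em gaps}.

Add $r-1$ sheets along $R_i'$. Over each of the two cylinders we now see the original $r$ sheets, branched over
$\{0\}\times I$, and $r-1$ new sheets, joined to one of the old ones over $\{\frac12\}\times I$. This is the situation of Lemma
\ref{move}. Apply the lemma in both cylinders, for every $i$.

Inserting one crossing between two parallel strands is the same, up to isotopy, as performing surgery on a half-twisted band
which joins them. The band may be taken in an arbitrarily thin neighborhood of the gap. The disc $D_i$, the disc $R_i'$ and the
two half-twisted bands form an embedded disc which meets $L$ in an arc of its boundary. These discs are disjoint for different $i$.
The new branch link is obtained from $L$ by replacing each such arc by the rest of the boundary of its disc. Hence it is a knot,
isotopic to $L$ inside $U$. After an isotopy supported in $U$, the map $f$ is $r$-fold along $L$ itself.

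\medskip
3.7. Step 5. The curve $f|L$ is smoothly immersed. A small neighborhood of any point of $L$ is a branched covering of a ball, and on
this neighborhood we may compose $f$ with a compactly supported diffeomorphism of the ball. By finitely many such changes we put
$f|L$ in general position, so that it is an embedding.

Let $V$ be a thin tubular neighborhood of $f(L)$. The component of $f^{-1}(V)$ containing $L$ is an $r$-fold cyclic covering of $V$
branched along the core, hence a tubular neighborhood of $L$. Remove its interior. What remains is identified with $M$ by an isotopy
which is fixed near $A$, and the restriction of $f$ to it is an immersion, tubular at $(T,\mu)$. It induces $\s$ outside $U$,
and therefore everywhere, since the rest is a collar. Proposition \ref{imm} is proved. \qed

\medskip
If $M$ is the exterior of a knot $L$ in a closed manifold $X$ and $A=\emptyset$, then the map $f:X\to S^3$ of Step 5 proves Theorem
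\ref{knots}. \qed

\section{Proof of Theorem \ref{main} in general}

4.1. Step 1. By attaching bands to $F$ inside $E$, and extending $\psi$ by the identity, we may assume that $\partial F$ is connected. This
does not change the manifolds $E_k$. Choose $m\ge1$ so that $\psi^m$ acts trivially on $H_1(F)$. Here and in the rest of this section
homology and cohomology have coefficients in $\Z/2$.

We shall find a number $g_0$ which works for all the manifolds $E_{2mn}$, $n\ge0$. This suffices. Indeed, $E_j$ contains a copy of $F$ and
$(E_j)_k=E_{j+k}$. So we can apply the result to $E_0,\dots,E_{2m-1}$, with $\psi$ and with $\psi^{-1}$, and take the largest of
finitely many numbers. For the same reason the sign convention in the definition of $E_k$ does not matter.

\medskip
4.2. Step 2. {\em An auxiliary manifold.} The torus $\R^2/\Z^2$ has the free orientation-reversing involution
$(x,y)\mapsto(x+\frac12,-y)$. Remove four small discs which it exchanges in pairs. Attach two copies $F$ and $\overline F$ of our
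surface to one pair of holes. We obtain an oriented surface $S$ with a free orientation-reversing involution $\iota_0$, which exchanges $F$
with $\overline F$ and also exchanges the two circles of $\partial S$. Let $c\subset S$ be a circle $y=\mathrm{const}$ which misses the holes,
and let $\beta$ be a component of $\partial S$.

Let $\Psi:S\to S$ be $\psi^m$ on $F$ and the identity elsewhere. Put
$$
\iota_1=\Psi\iota_0\Psi^{-1},\qquad \phi=\iota_1\iota_0=\Psi\circ(\iota_0\Psi^{-1}\iota_0).
$$
Thus $\phi$ is $\psi^m$ on $F$, is $\psi^{-m}$ on $\overline F$, and is the identity elsewhere. Define
$$
N=S\times[0,1]\,\big/\ (p,0)\sim(\iota_0p,0),\ \ (p,1)\sim(\iota_1p,1).
$$
This is an orientable 3-manifold. The surface $S=S\times\{\frac12\}$ divides it into twisted interval bundles $N_0$ and $N_1$ over the
one-sided surfaces $S/\iota_0$ and $S/\iota_1$. The boundary of $N$ is a single torus. Since $\iota_0=\iota_1$ on $\partial S$, this torus is
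fibered by the circles $\{p,\iota_0p\}\times[0,1]$, $p\in\partial S$. Let $\mu_N$ be one of them, and put $A=S\cup\partial N$.

\medskip
4.3. Step 3. {\em A second copy of $A$.} Let $P=\Sigma_{1,3}$, with boundary circles $b_0,b_1,b_2$, and put
$$
E'=E\cup(P\times S^1),
$$
where $b_0\times S^1$ is glued to $\partial E$ as in 1.2. The boundary of $E'$ consists of the tori $T_1=b_1\times S^1$ and $T_2=b_2\times S^1$.
Consider three disjoint surfaces in $E'$:

(a) the boundary of a thin product neighborhood $F\times[0,1]$ of $F$;

(b) the torus $\gamma\times S^1$, where $\gamma\subset P$ is a nonseparating simple closed curve;

(c) an annulus parallel into $T_1$, with boundary $b_1\times\{\pm1\}$.

\noindent Join (a) and (c) to (b) by two thin tubes. The tubes follow disjoint arcs in the complement of the torus (b), of the handlebody
bounded by (a), and of the solid torus cut off by (c). This complement is connected, since $\gamma$ does not separate $P$.

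The resulting orientable surface consists of $F\times\{0\}$ and $F\times\{1\}$, with opposite orientations, and of a torus with four holes. So we
can identify it with $S$ in such a way that:

(i) $F=F\times\{0\}$, $\overline F=F\times\{1\}$, and $\iota_0(p,0)=(p,1)$ for $p\in F$;

(ii) $c=\gamma\times\{\mathrm{point}\}$;

(iii) $\iota_0$ exchanges the points of $\partial S$ which lie on the same fiber of $T_1$.

\noindent Both in $N$ and in $E'$, the curves $\partial S$ cut the boundary torus into two annuli, one on each side of $S$. Hence the identification
extends to a homeomorphism from a neighborhood of $A$ in $N$ to a neighborhood of $S\cup T_1$ in $E'$, taking the fibers of $\partial N$ to those
of $T_1$. We orient $N$ so that it preserves orientation, and we write $A=S\cup T_1\subset E'$ as well.

The set $E'\setminus A$ is connected. Indeed, the handlebody and the solid torus communicate, through the tubes, with the far side of the
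nonseparating torus (b).

\medskip
4.4. Step 4. {\em Spin structures.}

\begin{lem}\label{spin}
There are spin structures on $N$ and on $E'$ which agree near $A$.
\end{lem}

\proof Spin structures near $S$ correspond to functions $q:H_1(S)\to\Z/2$ with $q(x+y)=q(x)+q(y)+x\cdot y$ \cite{J}. The value of $q$ on a simple closed
curve is $0$ exactly when the spin structure extends over a 2-handle attached along the curve. Changing the spin structure by a class in $H^1(S)$ adds this
class to $q$.

Fix $j\in\{0,1\}$ and let $\mathcal K$ be the kernel of $H_1(S)\to H_1(N_j)$. We claim that $q$ extends over $N_j$ if it vanishes on $\mathcal K$. Represent
$x\in\mathcal K$ by a simple closed curve, and attach a 2-handle to $N_j$ along it. The result is orientable, hence spin. So some spin structure on $N_j$ has
value $0$ on $x$. Then all of them do, because $H^1(N_j)$ annihilates $x$. Consequently a function $q$ vanishing on $\mathcal K$ differs from one that extends
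by a linear form vanishing on $\mathcal K$. Such a form comes from $H^1(N_j)$, which proves the claim.

We have $H_1(N_0)=H_1(F)\oplus H_1(\text{Klein bottle})$. The curves $c$ and $\beta$ vanish in this group, while the circle $x=\mathrm{const}$ of the torus
does not. So for $j=0$ the space $\mathcal K$ is spanned by
$$
c,\qquad\beta,\qquad x+\iota_0x\quad(x\in H_1(F)).
$$
For $j=1$ it is the same space, as $\Psi$ acts trivially on $H_1(S)$. The intersection form vanishes on $\mathcal K$, so $q$ is linear there.

Take any spin structure on $E'$. Since $F$ and $\overline F$ are parallel, it satisfies $q(x+\iota_0x)=0$. The classes in $H^1(P,b_0)$ take arbitrary values on
$\gamma$ and $b_1$, and they pull back to $E'$. Changing the spin structure by such a class, we achieve $q(c)=q(\beta)=0$. Its restriction to $S$ now extends over
$N_0$ and over $N_1$.

We have found spin structures on $N$ and $E'$ which agree near $S$. Their difference on $A$ lies in the image of $H^1(A,S)$. This group is generated by the classes
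dual to the cores of the two annuli $\partial N\cap N_j$. These cores are the boundaries of the surfaces $S/\iota_j\subset N$, which are disjoint from $S$. So the
difference is the restriction of a class in $H^1(N)$, and we remove it by changing the spin structure on $N$. \qed

\medskip
4.5. Step 5. {\em Two closed manifolds.} Use the spin structures of Lemma \ref{spin}. By Proposition \ref{imm}, with the empty polyhedron, there is an immersion
$f_0:N\to S^3$ which is tubular at $(\partial N,\mu_N)$ and induces the chosen spin structure. We take it smooth. By Corollary \ref{fill} we can fix $g_1$ and extend
the flat conformal structure to
$$
\widehat N=N\cup(\Sigma_{g_1,1}\times S^1),
$$
where the fibers are glued to the fibers of $\partial N$, and $\partial\Sigma_{g_1,1}\times\{\pm1\}$ is glued to $\partial S$.

Now regard $f_0$ as an immersion of a neighborhood of $A$ in $E'$. By Proposition \ref{imm} it extends to an immersion of $E'$ which is tubular at $T_2$, with
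respect to the fiber. Along $T_1$ attach the same piece $\Sigma_{g_1,1}\times S^1$, with the same structure, as in $\widehat N$. Along $T_2$ use Corollary \ref{fill}
to attach $\Sigma_{g_2,1}\times S^1$, gluing the boundary of the base to $b_2\times\{1\}$. Here $g_2$ is any sufficiently large integer. We obtain a flat conformal
structure on
$$
E(g),\qquad g=1+g_1+g_2 .
$$
This determines $g_0$.

The closed two-sided surface
$$
\widehat S=S\cup(\Sigma_{g_1,1}\times\{\pm1\})
$$
lies both in $\widehat N$ and in $E(g)$. By construction, the two flat conformal structures coincide on a neighborhood of it.

\medskip
4.6. Step 6. {\em Grafting.} Extend $\iota_0$ and $\iota_1$ to $\widehat S$ by exchanging the two copies of $\Sigma_{g_1,1}$. Then $\phi$ extends by the identity. The surface
$\widehat S$ divides $\widehat N$ into the twisted interval bundles of the extended involutions. In other words, $\widehat N$ is the quotient of $\widehat S\times\R$ by the
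freely acting group generated by
$$
(p,t)\mapsto(\iota_0p,-t),\qquad(p,t)\mapsto(\iota_1p,2-t).
$$
The lifted flat conformal structure on $\widehat S\times\R$ is invariant under the product of these maps,
$$
(p,t)\mapsto(\phi p,t+2).
$$
Therefore, for every $n\ge1$, both boundary components of the slab $\widehat S\times[\frac12,\frac12+2n]$ have two-sided neighborhoods isomorphic to a neighborhood of
$\widehat S$ in $E(g)$. The two isomorphisms induce the same coorientation, and on the surface they differ by $\phi^n$.

Cut $E(g)$ along $\widehat S$ and insert this slab. We obtain a closed manifold with a flat conformal structure. Topologically it is $E(g)$ cut along $\widehat S$ and reglued
by $\phi^n$. Outside $F\times\{0,1\}$ this regluing is trivial. Along $F\times\{0\}$ it is $\psi^{mn}$. Along $F\times\{1\}$ it is $\psi^{-mn}$, but there the coorientation of
$\widehat S$ is opposite. So the two twists add up, and the manifold is $E_{2mn}(g)$.

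The number $g_0$ was chosen before $n$. By Step 1, Theorem \ref{main} follows. \qed

\section{Appendix: finite coverings}

\begin{lem}\label{prime}
Let $Y\ne S^3$ be a closed oriented prime 3-manifold. There are a connected covering $Y'\to Y$ of finite degree $d$ and an integer $n$, $0\le n\le d/2-1$, such that
$Y'\#n(S^1\times S^2)$ admits a flat conformal structure.
\end{lem}

\proof We use geometrization. Some finite covering of $Y$ is either conformally flat or a surface bundle over the circle, as the following list shows.

(a) Geometric manifolds are conformally flat unless the geometry is $\widetilde{SL_2}$, Nil or Sol.

(b) An $\widetilde{SL_2}$-manifold is finitely covered by circle bundles over surfaces of arbitrarily large genus, to which Theorem \ref{bundles} applies.

(c) Nil- and Sol-manifolds are finitely covered by torus bundles.

(d) A non-geometric graph manifold has a conformally flat finite covering, by Kapovich \cite{Ka2}.

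(e) If the torus decomposition is nontrivial and contains a hyperbolic piece, then a finite covering fibers over the circle, by Przytycki and Wise \cite{PW}.

If $Y$ has a conformally flat finite covering, take $n=0$. We can arrange $d\ge2$, since $\pi_1Y$ is nontrivial and residually finite.

Otherwise $Y$ is finitely covered by the mapping torus of a homeomorphism $\psi$ of a closed surface $\Phi$. We may assume that $\psi$ is the identity near a disc. Let $F$ be the
complement of that disc, $E=(\Phi\times S^1)\#(D^2\times S^1)$ and $\mu=\partial D^2$. As in 1.5, $E_k(g)$ is the connected sum of the mapping torus of $\psi^k$ with
$2g$ copies of $S^1\times S^2$. By Theorem \ref{main} we can take $n=2g_0$ for all $k$, while the degree of the covering tends to infinity with $k$. \qed

\medskip
\noindent{\em Proof of Theorem \ref{virtual}.} Let $Y=Y_1\#\cdots\#Y_m$, $m\ge2$, be the prime decomposition, realized by $m-1$ disjoint spheres. Let $Y_i',d_i,n_i$ be given by
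Lemma \ref{prime}, and let $D$ be a common multiple of the $d_i$. Let $\pi_1Y_i$ act on $\{1,\dots,D\}$ as on $D/d_i$ copies of $\pi_1Y_i/\pi_1Y_i'$. This defines an action of the free
product $\pi_1Y$, hence a covering of $Y$ of degree $D$, possibly disconnected.

Consider the graph dual to the lifted spheres. It has $(m-1)D$ edges, and for each $i$ it has $D/d_i$ vertices corresponding to punctured copies of $Y_i'$. Give such a vertex the weight
$n_i+1$. The total weight is
$$
\sum_i\frac D{d_i}(n_i+1)\le\frac{mD}2\le(m-1)D .
$$
So in some component of the graph the number of edges is at least the total weight. The first Betti number $b$ of this component is then greater than the sum of the numbers $n_i$ over
its vertices. The corresponding component of the covering is the connected sum of the manifolds $Y_i'$ at these vertices and of $b$ copies of $S^1\times S^2$. It is thus a connected sum of
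conformally flat manifolds, and so it is conformally flat \cite{Kul}. \qed

\end{document}
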